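\documentclass{amsart}
\usepackage[left=4cm, right=4cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\title{The logarithmic Beauville--Bogomolov decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
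We prove the Beauville--Bogomolov decomposition and the Bochner principle for projective, vertical, saturated log smooth spaces with numerically trivial log canonical bundle. This includes the projective d-semistable normal crossing Calabi--Yau varieties of every dimension.
\end{abstract}

\maketitle

\section{Introduction}

By the Beauville--Bogomolov theorem \cite{Bog,Bea}, a smooth complex projective variety with numerically trivial canonical bundle has a finite \'etale cover which is a product of an abelian variety, strict Calabi--Yau varieties and irreducible symplectic varieties. Its companion is the Bochner principle: a non-zero holomorphic tensor field on such a variety has no zeros, and the tensor fields on the cover are the invariants of a product of special linear and symplectic groups. Both results rest on Ricci-flat metrics. They have been extended to klt varieties \cite{Dru,GGK,HP}, while the decomposition fails for log canonical ones \cite{BFPT}.

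This leaves open the reducible spaces which arise as limits of Calabi--Yau manifolds. Here we prove both results for the log smooth ones.

Let $S=\Spec(\NN\to\CC)$ be the standard log point. A \emph{Kulikov space} is a connected projective fs log scheme $X$ which is log smooth, saturated and vertical over $S$, and whose log canonical bundle $\omega_{X/S}$ is numerically trivial. Thus $X$ is \'etale locally the zero scheme of a monomial on a toric variety, and this zero scheme is the reduced toric boundary. We write $T_X$ for the log tangent bundle over $S$ and $\Omega_X$ for its dual. A \emph{log tensor} is a global section of some $T_X^{\otimes p}\otimes\Omega_X^{\otimes q}$. Given a reductive group $H\subseteq \mathrm{SL}_d(\CC)$, where $d=\dim X$, we say that $X$ has \emph{holonomy} $H$ if the frame bundle of $T_X$ has a reduction to $H$ for which every log tensor is induced by an $H$-invariant tensor on $\CC^d$.

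Put $R=\CC[[t]]$ and $K=\CC((t))$. A \emph{Kulikov model} of a smooth $K$-variety is a flat projective model over $R$ which is log smooth for the log structure defined by its special fiber, has reduced connected special fiber, and has trivial log canonical bundle. Its special fiber is a Kulikov space. By \emph{base change} we mean extracting a root of $t$. This changes neither the scheme underlying a Kulikov space nor its log tangent bundle.

\begin{thm}[Decomposition]\label{thm:dec}
Let $X$ be a Kulikov space. After a base change, there are a finite Kummer \'etale surjection $Y\to X$ of Kulikov spaces and Kulikov spaces $F_0,\dots,F_r$, of dimensions $d_0,\dots,d_r$, with the following properties.
\begin{enumerate}
\item $T_{F_0}$ is trivial. For $i\geq1$, the space $F_i$ has holonomy $H_i=\mathrm{SL}_{d_i}$ with $d_i\geq3$, or $H_i=\mathrm{Sp}_{d_i}$ with $d_i\geq 2$ even.
\item $Y$ and $F_0\times_S\dots\times_S F_r$ are the special fibers of two Kulikov models of the same variety.
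\item $T_Y=T_0\oplus\dots\oplus T_r$, where $T_i$ is an involutive subbundle of rank $d_i$ and $T_0$ is trivial. The space $Y$ has holonomy $H_1\times\dots\times H_r$, with $H_i$ acting on $T_i$.
\item The foliations $T_i$ have compact log smooth leaves. More precisely, for every smooth point $y$ of $Y$ there are, after a further base change, a Kulikov space $F$ and a morphism $g\colon F\to Y$ such that $y\in g(F)$ and $dg$ identifies $T_F$ with $g^*T_i$.
\end{enumerate}
\end{thm}

\begin{thm}[Bochner principle]\label{thm:boch}
A non-zero log tensor on a Kulikov space $X$ vanishes nowhere. If $X$ is the special fiber of a Kulikov model, then every log tensor on $X$ extends to that model.
\end{thm}

In dimension two, Kulikov spaces are understood through the classification of Kulikov and Persson--Pinkham \cite{Kul,PP} and the smoothing theorem of Friedman \cite{Fri}. Degenerations of irreducible symplectic manifolds are studied in \cite{Nag,KLSV}. To our knowledge, neither theorem was known in dimension at least three.

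The proofs occupy \S\ref{sec:proofs}. The unobstructedness theorem of Felten--Petracci \cite{FP} provides a projective smoothing of an \'etale cover of $X$, and the classical theorem applies to its generic fiber. This much follows from known results. The new work is the return to the special fiber, in three steps. First, the Gauss--Manin connection shows that the splitting of the tangent bundle acquires no poles. Second, a dimension count shows that the closures of the leaves become log smooth after a toroidal modification and normalization. Third, we exclude log tensors which exist only on the special fiber. Having no Ricci-flat metric there, we use a Tannaka group in the spirit of Balaji--Koll\'ar \cite{BK} and let the Atiyah class play the role of the curvature. The symmetry of this class is used in \cite{Kap}, and the use of prolongations for holomorphic $G$-structures follows \cite{KO,HM}.

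\subsection{Applications}

\subsubsection*{Normal crossing varieties}
A d-semistable normal crossing variety carries a log structure of semistable type over $S$, whose log canonical bundle is the dualizing sheaf \cite{KN}. So both theorems apply to every connected projective d-semistable normal crossing variety with numerically trivial dualizing sheaf. No smoothing has to be given, and no cohomology group has to vanish.

The group $\prod H_i$ has no invariants of positive degree in the symmetric algebra of its standard representation or of the dual. Hence:

\begin{cor}
If $d_0=0$ in Theorem~\ref{thm:dec}, then $\Sym^m\Omega_X$ and $\Sym^mT_X$ have no non-zero sections for any $m\geq1$.
\end{cor}

\subsubsection*{Existence of Kulikov models}
A product of Kulikov models is a Kulikov model. Propositions~\ref{prop:split} and~\ref{prop:leaf} give a converse.

\begin{cor}
Let $W$ be a product of an abelian variety, strict Calabi--Yau varieties and irreducible symplectic varieties over $K$. Then $W$ has a Kulikov model after a base change if and only if each factor does.
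\end{cor}

\subsection{Generalizations}

Let $Q\neq0$ be a sharp toric monoid. A vertical saturated log smooth space over $\Spec(Q\to\CC)$ can be pulled back to $S$ along a local homomorphism $Q\to\NN$, without changing the scheme or its log tangent bundle. The first assertion of Theorem~\ref{thm:boch} therefore holds over these log points too.

Three other generalizations are false. Verticality cannot be dropped: the pair formed by $\PP^2$, the conic $xy=1$ and the line at infinity is log Calabi--Yau, and the log vector field $x\partial_x-y\partial_y$ vanishes at the origin. Log smooth limits cannot be replaced by klt limits in the extension statement: the smooth locus of a Kummer quartic has non-zero symmetric $2$-differentials, while a smooth quartic has none. Finally, Example~\ref{ex} shows that the leaves in Theorem~\ref{thm:dec}(4) can jump by flops, so the two spaces in (2) need not be related by log modifications. We do not treat non-projective spaces.

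\subsection*{Notation and conventions}
Let $W$ be a smooth projective variety of dimension $d$ whose geometric \'etale fundamental group and canonical bundle are trivial. It is \emph{strict Calabi--Yau} if $d\geq3$ and $H^0(W,\Omega^p)=0$ for $0<p<d$. It is \emph{irreducible symplectic} if $d\geq2$ and its algebra of global forms is generated by a symplectic form. Models over $R$ are denoted by $\cX,\cY,\cF$ and their special fibers by $X,Y,F$. On a model, $T$ and $\Omega^p$ always denote the relative log bundles.

\section{Tannaka groups, prolongations and lattices}

\subsection{Semistable bundles on normal crossing schemes}

In this subsection, $Y$ is a connected projective simple normal crossing scheme over $\CC$. A \emph{stratum} is a connected component of an intersection of irreducible components of $Y$. Strata are smooth and projective.

\begin{definition}
An open subset $U\subseteq Y$ is \emph{large} if $Z\setminus U$ has codimension at least $2$ in $Z$ for every stratum $Z$.
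\end{definition}

\begin{lemma}\label{lem:ext}
Let $U\subseteq Y$ be large.
\begin{enumerate}
\item For a vector bundle $E$ on $Y$, the map $H^j(Y,E)\to H^j(U,E)$ is bijective for $j=0$ and injective for $j=1$.
\item Line bundles on $U$ and finite \'etale covers of $U$ extend to $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because $Y$ is Cohen--Macaulay and $Y\setminus U$ has codimension at least $2$.

(2) On a stratum $Z$, these objects and their isomorphisms extend uniquely from $Z\cap U$ to $Z$. For covers this is purity of the branch locus. We obtain objects on the components of $Y$, with isomorphisms on the double intersections which satisfy the cocycle condition. On a simple normal crossing scheme, vector bundles and their homomorphisms can be glued from such data, by Milnor patching and induction on the number of components. This applies to line bundles and to finite \'etale algebras.
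\end{proof}

Let $\cC(Y)$ be the following category. An object is a vector bundle on a large open subset whose restriction to every stratum $Z$ of positive dimension is slope semistable of degree zero for \emph{every} ample divisor on $Z$. Here a bundle on $Z\cap U$ is identified with its reflexive extension. Morphisms are homomorphisms defined on some large open subset.

The first Chern class $c$ of an object is numerically trivial on each stratum. Indeed, if $n=\dim Z\geq2$, then differentiating the identity $c\cdot A^{n-1}=0$ in the ample class $A$ gives $c^2\cdot A^{n-2}=0$, and the Hodge index theorem applies.

\begin{proposition}\label{prop:tann}
$\cC(Y)$ is a Tannakian category over $\CC$.
\end{proposition}

\begin{proof}
Duals and tensor products of semistable sheaves are semistable \cite[Theorem~3.1.4]{HL}, and $\End(\cO)=\CC$ by Lemma~\ref{lem:ext}.

Let $\varphi\colon E\to E'$ be a morphism and let $Z$ be a stratum. By semistability, the image of $\varphi|_Z$ has degree $\geq0$ and its saturation has degree $\leq0$. So both degrees vanish, and the two sheaves agree in codimension one. Therefore $\varphi|_Z$ has constant rank $r_Z$ outside a subset of codimension $2$, and its kernel and cokernel are semistable of degree zero.

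In particular $r_{Z'}=r_Z$ for every stratum $Z'$ of codimension one in $Z$. As $Y$ is connected, all the $r_Z$ are equal. Hence $\varphi$ has constant rank on a large open subset. Since $Y$ is reduced, the kernel and cokernel of $\varphi$ are vector bundles there and commute with restriction to the strata. Thus $\cC(Y)$ is abelian. The stalk at a generic point is a fiber functor.
\end{proof}

The Tannakian subcategory $\langle E\rangle$ generated by an object $E$ is neutral, because $\CC$ is algebraically closed \cite{Del}. So it is the category of representations of a linear algebraic group $G(E)$, which acts faithfully on the vector space corresponding to $E$.

\begin{lemma}\label{lem:conn}
Let $E$ be a vector bundle on $Y$ such that $\pi^*E\in\cC(Y')$ for every connected finite \'etale cover $\pi\colon Y'\to Y$. Then $G(\pi^*E)$ is a closed subgroup of $G(E)$, and it is connected for a suitable $\pi$.
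\end{lemma}

\begin{proof}
An object of $\langle E\rangle$ is a quotient of two subbundles of a sum of tensor powers of $E$ and $E^*$, and both subbundles have numerically trivial determinant on the strata. This description is preserved by $\pi^*$. Since $\pi^*E\in\cC(Y')$, we get an exact tensor functor $\langle E\rangle\to\langle\pi^*E\rangle$. Every object of the target is a subquotient of an object in the image, so $G(\pi^*E)\to G(E)$ is a closed immersion.

Let $G=G(E)$ and $\Gamma=G/G^\circ$. The algebra of functions on $\Gamma$ corresponds to a $\Gamma$-torsor over a large open subset. This torsor is connected, because the only invariant functions on $\Gamma$ are the constants. By Lemma~\ref{lem:ext} it extends to a connected cover $\pi$. The torsor becomes trivial on that cover, so $G(\pi^*E)\subseteq G^\circ$. We repeat this until the descending chain of closed subgroups stops.
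\end{proof}

\subsection{Prolongations}

The \emph{prolongation} of a complex Lie algebra $\fg\subseteq\mathfrak{gl}(V)$ is
\[
\fg^{(1)}=\{B\in\Sym^2V^*\otimes V\mid B(v,-)\in\fg\text{ for all }v\in V\}.
\]

\begin{thm}[Cartan, Kobayashi--Nagano \cite{KoNa}]\label{thm:cartan}
If $\fg$ acts irreducibly on $V$ and $\fg^{(1)}\neq0$, then $\fg$ contains the identity, or $\fg=\mathfrak{sl}(V)$, or $\fg=\mathfrak{sp}(V)$ for some symplectic form.
\end{thm}

\begin{lemma}\label{lem:prol}
Suppose that $\fg$ preserves a decomposition $V=\bigoplus V_j$, and that its image $\fg_i$ in $\mathfrak{gl}(V_i)$ is irreducible and traceless. If $B(V,V_i)\neq0$ for some $B\in\fg^{(1)}$, then $\fg_i$ is $\mathfrak{sl}(V_i)$ or $\mathfrak{sp}(V_i)$. Moreover $\fg$ contains $\fg_i$, acting by zero on the other summands.
\end{lemma}

\begin{proof}
For $j\neq i$ we have $B(V_j,V_i)\subseteq V_i\cap V_j=0$. So $B$ restricts to a non-zero element of $\fg_i^{(1)}$, and Theorem~\ref{thm:cartan} gives the first claim. For $v\in V_i$, the map $B(v,-)$ kills the other summands. Hence $\fg\cap\mathfrak{gl}(V_i)$ is a non-zero ideal of the simple Lie algebra $\fg_i$.
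\end{proof}

\subsection{Canonical lattices}

Let $M$ be a finite-dimensional $K$-vector space with a connection. An $R$-lattice $\Lambda\subseteq M$ is \emph{canonical} if it is stable under $\nabla_{t\,d/dt}$ and the induced endomorphism of $\Lambda/t\Lambda$ is nilpotent. The elements of $\Lambda\setminus t\Lambda$ are then called \emph{primitive}. Tensor products, symmetric powers and exterior powers of canonical lattices are canonical. So is the intersection of a canonical lattice with a horizontal subspace.

\begin{lemma}\label{lem:latt}
There is at most one canonical lattice in $M$. Consequently, an injective horizontal map between spaces with canonical lattices sends primitive elements to primitive elements.
\end{lemma}

\begin{proof}
Let $\Lambda,\Lambda'$ be canonical, with residues $N,N'$. Let $a$ be the least integer with $t^a\Lambda\subseteq\Lambda'$. Multiplication by $t^a$ induces a non-zero map $\varphi\colon\Lambda/t\Lambda\to\Lambda'/t\Lambda'$ with $N'\varphi-\varphi N=a\varphi$. The operator $\varphi\mapsto N'\varphi-\varphi N$ is nilpotent, so $a=0$. By symmetry $\Lambda=\Lambda'$.
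\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Toroidal models}

A flat projective $R$-scheme is \emph{toroidal} if, at every closed point, it is \'etale locally isomorphic to a chart
\begin{equation}\label{eq:chart}
\Spec R[P][z_1,\dots,z_e]/(\chi^\rho-t),
\end{equation}
where $P$ is a sharp toric monoid and $\rho\neq0$ lies in its interior. Equivalently, it has smooth generic fiber and is log smooth over $R$ for the divisorial log structure. It is \emph{semistable} if, in addition, it is regular and its special fiber is a reduced simple normal crossing divisor. All log modifications below are projective. We recall three standard operations on a toroidal model $\cX$.

\begin{enumerate}
\item[(a)] The normalization of a base change of $\cX$ is toroidal, and its special fiber is reduced if the degree is sufficiently divisible. If $X$ is already reduced, no normalization is needed.
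\item[(b)] The normalization of $\cX$ in a finite \'etale cover of the generic fiber is Kummer \'etale over $\cX$, hence toroidal \cite[Theorem~3.3]{Moc}.
\item[(c)] After a base change, $\cX$ has a semistable log modification \cite{KKMS,Niz}. Every log modification $\pi\colon\cX'\to\cX$ satisfies $R\pi_*\cO_{\cX'}=\cO_\cX$, and therefore $\pi_*\cO_{X'}=\cO_X$.
\end{enumerate}
In each case the new log tangent bundle is the pull-back of the old one. In particular, (c) does not change the log tensors on a reduced special fiber.

\begin{thm}[{\cite{Ste,IKN}, \cite[Theorem~1.10]{FFR}}]\label{thm:hodge}
Let $\cX$ be toroidal with reduced special fiber. The modules $H^q(\cX,\Omega^p)$ are free and commute with reduction modulo $t$, and the Hodge--de Rham spectral sequence degenerates at $E_1$. If $\cX$ is semistable, then $\mathbb H^p(\cX,\Omega^\bullet)$ is a canonical lattice in $H^p_{\mathrm{dR}}(\cX_K)$ for the Gauss--Manin connection.
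\end{thm}

The algebraic closure $\overline K$ is isomorphic to $\CC$ as a field, so the following classical results hold over it.

\begin{thm}\label{thm:class}
Let $W$ be a smooth projective $\overline K$-variety of dimension $d$ with trivial canonical bundle.
\begin{enumerate}
\item \cite{Bea} A finite \'etale cover of $W$ is a product of an abelian variety, strict Calabi--Yau varieties and irreducible symplectic varieties.
\item \cite{Ver} If $W$ is irreducible symplectic, the cup product $\Sym^{d/2}H^2_{\mathrm{dR}}(W)\to H^d_{\mathrm{dR}}(W)$ is injective.
\item \cite{Yau}, \cite[Chapter~IV]{Kob} If $d\geq2$ and $c_2(W)\cdot L^{d-2}=0$ for an ample $L$, then $W$ is an \'etale quotient of an abelian variety.
\end{enumerate}
\end{thm}

\subsection{Projective smoothings}

\begin{thm}[Felten--Petracci \cite{FP}]\label{thm:btt}
Let $P\to S$ be proper, log smooth and saturated, with trivial log canonical bundle. Then every log smooth deformation of $P$ over $R/(t^k)$ lifts to $R/(t^{k+1})$.
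\end{thm}

We need to carry a polarization along. The passage to a $\PP^1$-bundle in the next proof is due to Iacono--Manetti \cite{IM}; for its logarithmic version see \cite[Theorem~16.2]{Fel}.

\begin{proposition}\label{prop:smooth}
A Kulikov space $X$ with $\omega_{X/S}\simeq\cO_X$ is the special fiber of a Kulikov model.
\end{proposition}

\begin{proof}
Let $L$ be ample on $X$. Equip $P=\PP(\cO_X\oplus L)$ with the log structure coming from $X$ and from the two distinguished sections. Then $P\to S$ is proper, log smooth and saturated, and $\omega_{P/S}$ is the pull-back of $\omega_{X/S}$. Theorem~\ref{thm:btt} gives compatible deformations $P_k$ over $R/(t^k)$.

Let $D\simeq X$ be the section with normal bundle $L$. Its local equations define a global section of the ghost sheaf of $P$, which is also the ghost sheaf of $P_k$. The local lifts of this section to the log structure of $P_k$ cut out a subscheme $X_k\subseteq P_k$. Give $X_k$ the log structure induced by those sections of the log structure of $P_k$ which divide a power of the section $t$.

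On affine schemes, log smooth deformations are unique up to isomorphism, and isomorphisms lift from one order to the next \cite[\S3]{Kat}. So, locally along $D$, the space $P_k$ is the product of a deformation of $X$ with the log affine line, and $X_k$ is the zero section. Hence the $X_k$ are compatible log smooth deformations of $X$, and their normal bundles extend $L$. By Grothendieck's existence theorem they come from a flat projective $R$-scheme $\cX$.

By the same local uniqueness, the formal log scheme $(X_k)_k$ is \'etale locally the completion of a chart \eqref{eq:chart}. So $\cX$ is toroidal, by Artin approximation \cite{Art}. Both on $\cX$ and on the completed charts, the log structure consists of the functions which locally divide a power of $t$. This gives a morphism from the log structure induced by $\cX$ on $X$ to the original one. It is an isomorphism, because at a closed point both ghost sheaves are the monoid of effective Cartier divisors of the complete local ring which are supported on $t=0$.

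Finally, a generator of $\omega_{X/S}$ lifts to $\cX$ by Theorem~\ref{thm:hodge}. The lift has no zeros because $\cX$ is proper over $R$.
\end{proof}

\subsection{Splitting the log tangent bundle}

We call a Kulikov model $\cY$ \emph{split} if its generic fiber is given as a product $W_0\times\dots\times W_r$, where $W_0$ is an abelian variety and each other $W_i$ is strict Calabi--Yau or irreducible symplectic. Put $d_i=\dim W_i$ and $d=\sum d_i$. For $i\geq1$, put $H_i=\mathrm{SL}_{d_i}$ or $H_i=\mathrm{Sp}_{d_i}$ according to the type of $W_i$, and put $H=\prod H_i$.

\begin{proposition}\label{prop:split}
Let $\cY$ be a split Kulikov model. After a base change, the product decomposition of the tangent bundle of $\cY_K$ extends to a decomposition $T=T_0\oplus\dots\oplus T_r$ on $\cY$. The bundle $T_0$ and all $\det T_i$ are trivial, and $T_i$ has a symplectic form if $W_i$ is symplectic. In particular, the frame bundle of $T$ reduces to $H$ over $\cY$.
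\end{proposition}

\begin{proof}
By (c) we may assume that $\cY$ is semistable, since forms and projectors descend along log modifications. Let $\Lambda^p\subseteq H^p_{\mathrm{dR}}(\cY_K)$ be the canonical lattice. By Theorem~\ref{thm:hodge}, $H^0(\cY,\Omega^p)$ is a direct summand of $\Lambda^p$. So a $p$-form on $\cY_K$ extends to $\cY$ if and only if its class lies in $\Lambda^p$. The spaces $H^p_{\mathrm{dR}}(W_i)$ are horizontal subspaces and inherit canonical lattices.

We define spaces $M_i$ with primitive elements $m_i$, and $d_i$-forms $\theta_i$ on $\cY$.
\begin{itemize}
\item Let $\alpha_1,\dots,\alpha_{d_0}$ be a basis of $H^0(\cY,\Omega^1)$. Their product $m_0$ is primitive in $M_0=\bigwedge^{d_0}H^1_{\mathrm{dR}}(W_0)$. Put $\theta_0=\alpha_1\wedge\dots\wedge\alpha_{d_0}$.
\item If $W_i$ is strict Calabi--Yau, scale its volume form $\theta_i$ so that its class $m_i$ is primitive in $M_i=H^{d_i}_{\mathrm{dR}}(W_i)$.
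\item If $W_i$ is symplectic, scale its symplectic form $\sigma_i$ so that its class is primitive. Then $m_i=[\sigma_i]^{d_i/2}$ is primitive in $M_i=\Sym^{d_i/2}H^2_{\mathrm{dR}}(W_i)$. Put $\theta_i=\sigma_i^{d_i/2}$.
\end{itemize}
The cup product $\bigotimes M_i\to H^d_{\mathrm{dR}}(\cY_K)$ is horizontal. It is injective by the K\"unneth formula and Theorem~\ref{thm:class}(2). By Lemma~\ref{lem:latt}, the class of $\theta=\theta_0\wedge\dots\wedge\theta_r$ is primitive. Hence $\theta$ generates $H^0(\cY,\Omega^d)\simeq R$. As $\Omega^d$ is trivial, $\theta$ has no zeros.

Let $\widehat\theta_i$ be the product of the $\theta_j$ with $j\neq i$. On the generic fiber, the component $v_i$ of a vector field $v$ along $W_i$ is determined by
\[
\iota_{v_i}(\theta_i\wedge\widehat\theta_i)=(\iota_v\theta_i)\wedge\widehat\theta_i .
\]
Contraction with $\theta$ is an isomorphism $T\to\Omega^{d-1}$ on $\cY$. So the projectors $v\mapsto v_i$ are regular on $\cY$, and we let $T_i$ be their images. Each $\theta_i$ is a section of $\det T_i^*$, and it has no zeros because $\theta$ has none. Thus the $\alpha_j$ are a frame of $T_0^*$, and $\sigma_i$ is non-degenerate on $T_i$.
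\end{proof}

The $T_i$ are involutive, because this holds on the generic fiber. Since $\bigwedge^pT_i^*$ is a direct summand of $\Omega^p$, Theorem~\ref{thm:hodge} gives
\begin{equation}\label{eq:forms}
h^0\bigl(Y,\textstyle\bigwedge^pT_i^*\bigr)=h^0(W_i,\Omega^p).
\end{equation}

\subsection{Leaves}

\begin{proposition}\label{prop:leaf}
Let $\cY$ and $T_i$ be as in the conclusion of Proposition~\ref{prop:split}, and let $y$ be a smooth closed point of $Y$. After a base change, there are a Kulikov model $\cF$ of $W_i$ and a morphism $g\colon\cF\to\cY$ such that $y\in g(F)$ and $dg$ is an isomorphism $T_\cF\to g^*T_i$.
\end{proposition}

\begin{proof}
Put $k=d_i$. By Hensel's lemma, $y$ lies on a section of $\cY$. Let $Z\subseteq\cY$ be the closure of the copy of $W_i$ through the generic point of this section. Then $\dim Z=k+1$. We are free to make base changes and log modifications, replacing $Z$ by the new closure. So we assume that $\cY$ is semistable.

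\emph{Step 1: we may assume that}
\begin{equation}\label{eq:proper}
\dim(Z\cap V)\leq k+1-c
\end{equation}
\emph{for every open stratum $V\subseteq Y$ of codimension $c$ in $\cY$ which meets $Z$.}

This is the usual argument for tropical compactifications, cf.\ \cite{Tev}. Choose a resolution $\widetilde Z\to Z$ which is an isomorphism over $K$ and whose special fiber has simple normal crossing support. It induces a map $u$ from the cone complex of $\widetilde Z$ to that of $\cY$. Cutting with finitely many rational hyperplanes, we subdivide the latter so that $u(\tau)$ is a union of cones for every cone $\tau$. This property survives refinements and changes of the lattices. By (c), we may therefore assume that the subdivision defines a semistable model, which we rename $\cY$.

The normalized base change of $\widetilde Z$ has a log modification $\widetilde Z'$ with cones $\tau\cap u^{-1}(\sigma)$, and $\widetilde Z'$ maps onto $Z$. Suppose that an open stratum of $\widetilde Z'$, with cone $\tau'$, maps into $V$, with cone $\sigma$. Then $\tau'=\tau\cap u^{-1}(\sigma)$, where $\tau$ is the smallest old cone containing $\tau'$. The set $u(\tau)$ meets the interior of $\sigma$, so it contains $\sigma$. Hence $u(\tau')=\sigma$ and $\dim\tau'\geq c$. The stratum thus has dimension at most $k+1-c$, which proves \eqref{eq:proper}.

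\emph{Step 2: local structure of $Z$.}
Let $p$ be a closed point of $Z\cap V$. Choose local equations $x_1,\dots,x_c$ of the components of $Y$ through $p$, with $x_1\cdots x_c=t$. Log vector fields are tangent to $V$. The resulting map $a\colon T|_p\to T_pV$ has a kernel of dimension $c-1$, whose dual is spanned by the $d\log x_j$. So $s=\dim a(T_i|_p)$ satisfies $s\geq k+1-c$.

Choose functions $z_1,\dots,z_s$ vanishing at $p$ whose differentials give a basis of the dual of $a(T_i|_p)$. Sections of $T_i$ preserve the ideal of $Z$, since they do so over $K$ and $Z$ is flat over $R$. They therefore act as derivations on $A=\widehat\cO_{Z\cap V,p}$, and there are $s$ of them with $\det(D_jz_l)$ a unit. By Zariski's lemma \cite[Theorem~30.1]{Mat}, $A$ is a power series ring in $z_1,\dots,z_s$ over a subring isomorphic to $A/(z_1,\dots,z_s)$. Comparing with \eqref{eq:proper}, we obtain
\[
s=k+1-c,\qquad \ker a\subseteq T_i|_p,\qquad \dim A/(z_1,\dots,z_s)=0.
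\]
Consider the map, defined near $p$,
\[
h=(x,z)\colon\cY\dashrightarrow B=\Spec R[x_1,\dots,x_c,z_1,\dots,z_s]/(x_1\cdots x_c-t).
\]
The first two relations say that $dh\colon T_i\to h^*T_B$ is an isomorphism near $p$. The third says that $h|_Z$ is quasi-finite at $p$. The generic fiber $Z_K$ is smooth with tangent bundle $T_i$. So, near $p$, the map $h|_Z$ is \'etale away from $t=0$.

\emph{Step 3: conclusion.}
Let $\cF$ be the normalization of $Z$ and let $g\colon\cF\to\cY$ be the induced map. At a point over $p$, the henselization of $\cF$ is a normal finite cover of the henselization of $B$, branched only along the simple normal crossing divisor $t=0$. By Abhyankar's lemma it is Kummer \'etale. Thus $\cF$ is toroidal, and $T_\cF\to g^*h^*T_B$ is an isomorphism.

The map $dg$ has image in $g^*T_i$, because this holds over $K$. By Step~2 it is therefore an isomorphism onto $g^*T_i$. In particular $\det T_\cF$ is trivial. After one more base change as in (a), $\cF$ is a Kulikov model. Its image in the original model is the original $Z$, which contains $y$.
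\end{proof}

\subsection{Holonomy}

\begin{proposition}\label{prop:hol}
Let $\cY$ be as in the conclusion of Proposition~\ref{prop:split}. Then every log tensor on $Y$ is induced by an $H$-invariant tensor. In particular it extends to $\cY$, and it has no zeros unless it is zero.
\end{proposition}

\begin{proof}
By (c) we may assume that $\cY$ is semistable.

\emph{Step 1: $T_Y$ belongs to $\cC(Y)$.}
Let $Z$ be a stratum which is cut out by $c$ components of $Y$, and let $D\subseteq Z$ be the divisor cut out by the other components. There is an exact sequence
\[
0\longrightarrow\cO_Z^{\,c-1}\longrightarrow T|_Z\longrightarrow T_Z(-\log D)\longrightarrow0 ,
\]
so $K_Z+D\sim0$. By a theorem of Campana--P\u aun \cite{CP}, when $K_Z+D$ is pseudo-effective, every torsion-free quotient of $\Omega_Z(\log D)$ has non-negative degree for every ample divisor. Hence $T_Z(-\log D)$ and $T|_Z$ are semistable of degree zero.

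Let $G=G(T_Y)$, and let $V=\bigoplus V_i$ be the representation corresponding to $T_Y=\bigoplus T_i$. The projectors and forms of Proposition~\ref{prop:split} are $G$-invariant, so $G\subseteq H$. By Lemma~\ref{lem:ext}(1), the log tensors on $Y$ are the $G$-invariant tensors on $V$. The $H$-invariant tensors inject into the log tensors through the reduction of the frame bundle. Comparing dimensions, we see that it is enough to prove $G=H$.

A connected finite \'etale cover of $Y$ lifts to $\cY$, and the lift is a semistable Kulikov model. Its generic fiber is $W_0'\times W_1\times\dots\times W_r$ for a geometrically connected \'etale cover $W_0'\to W_0$. By Hensel's lemma $W'_0$ has a rational point, so it is an abelian variety. Thus the lift is again split, and Step~1 applies to it. By Lemma~\ref{lem:conn} we may assume that $G$ is connected. Let $\fg$ be its Lie algebra, and fix $i\geq1$.

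\emph{Step 2: $V_i$ is irreducible.}
Otherwise $T_i^*$ has a subobject of rank $p$ with $0<p<d_i$. By Lemma~\ref{lem:ext}, its determinant extends to a numerically trivial line bundle $N$ on $Y$ with a map $N\to\bigwedge^pT_i^*$. At a general point $y$, the image of this map is spanned by a non-zero decomposable form. Let $g\colon F\to Y$ be the leaf through $y$ given by Proposition~\ref{prop:leaf}.

We have $H^1(F,\cO_F)=0$ by Theorem~\ref{thm:hodge}, so the numerically trivial bundle $g^*N$ is torsion. A connected \'etale cover of $F$ lifts to a geometrically connected cover of $W_i$, so it is trivial. Hence $g^*N$ is trivial. We obtain a log $p$-form on $F$ which is non-zero and decomposable at some point.

Now apply Proposition~\ref{prop:split} and \eqref{eq:forms} to $\cF$. Either $F$ has no non-zero log $p$-form, or these forms are the multiples of $\sigma^{p/2}$ for an everywhere non-degenerate $2$-form $\sigma$. Such a power is nowhere decomposable for $0<p<d_i$. This is a contradiction.

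\emph{Step 3: the Atiyah class of $T_i$ is non-zero.}
For a vector bundle $E$ on $\cY$ or on $Y$, let $\mathrm{at}(E)\in H^1(\Omega^1\otimes\End E)$ be the class of the differences of local log connections. It commutes with restriction to the fibers. Let $L$ be ample on $\cY$, and consider
\[
\gamma=\mathrm{tr}\bigl(\mathrm{at}(T_i)^2\bigr)\cup\mathrm{at}(L)^{d-2}\in H^d(\cY,\Omega^d).
\]
The bundle $\Omega^d$ is the relative dualizing sheaf, so there is a trace map $H^d(\cY,\Omega^d)\to R$. Computing on the generic fiber, we find that the trace of $\gamma$ is the integer $\pm2\,c_2(T_i)\cdot L^{d-2}$.

If $\mathrm{at}(T_i|_Y)=0$, then $\gamma$ is divisible by $t$, and so this integer is zero. As $H^1(W_i,\cO)=0$, the bundle $L_{\overline K}$ is the exterior product of an ample bundle $L_i$ on $W_i$ and an ample bundle on the remaining factors. Hence $c_2(W_i)\cdot L_i^{d_i-2}=0$. This contradicts Theorem~\ref{thm:class}(3), because $W_i$ is simply connected.

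\emph{Step 4: the Atiyah class comes from the prolongation.}
Locally on $Y$, the bundle $\Omega_Y$ has a frame of closed forms. Declaring this frame to be flat defines a torsion-free log connection $\nabla_\alpha$ on $T_Y$. The difference of two torsion-free connections is symmetric. So $\mathrm{at}(T_Y)$ is the image of the class
\[
b=[\nabla_\alpha-\nabla_\beta]\in H^1(Y,\Sym^2\Omega_Y\otimes T_Y).
\]

By Step~2, applied to all $i\geq1$, the faithful representation $V$ is semisimple. So $G$ is reductive, and every injection of its representations splits. By Chevalley's theorem, $G$ is then the stabilizer of a vector $\tau$ in a finite sum $M$ of tensor spaces on $V$. The equivariant map
\[
\mu\colon\Sym^2V^*\otimes V\longrightarrow V^*\otimes M,\qquad \mu(B)(v)=B(v,-)\cdot\tau ,
\]
has kernel $\fg^{(1)}$. Choose an invariant complement $Q$ of this kernel. Then $\mu|_Q$ is split injective.

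All these representations and maps correspond to bundles and homomorphisms on a large open subset $U$, and $\tau$ corresponds to a section. On $U$, the class $\mu(b)$ is represented by $\nabla_\alpha\tau-\nabla_\beta\tau$, which is a coboundary. So the $Q$-component of $b|_U$ vanishes. In other words, $b|_U$ comes from the bundle corresponding to $\fg^{(1)}$.

\emph{Step 5: conclusion.}
The class $\mathrm{at}(T_i|_Y)$ is the image of $b$ under the projection to $\Omega_Y\otimes\End T_i$. It is non-zero by Step~3, and it remains non-zero on $U$ by Lemma~\ref{lem:ext}(1). By Step~4, some $B\in\fg^{(1)}$ satisfies $B(V,V_i)\neq0$. Lemma~\ref{lem:prol} now shows that $\fg$ contains its image $\fg_i$ in $\mathfrak{gl}(V_i)$, and that $\fg_i$ is $\mathfrak{sl}(V_i)$ or $\mathfrak{sp}(V_i)$.

If $W_i$ is symplectic, then $\fg_i\subseteq\mathrm{Lie}\,H_i$ forces equality. Suppose that $W_i$ is strict Calabi--Yau and that $\fg_i=\mathfrak{sp}(V_i)$. Then the connected group $G$ fixes a non-zero $2$-form on $V_i$, which contradicts \eqref{eq:forms}. So $\fg$ contains $\mathrm{Lie}\,H_i$ for every $i\geq1$, and $G=H$.
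\end{proof}

\subsection{Proof of Theorems~\ref{thm:dec} and~\ref{thm:boch}}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
The scheme $X$ is \'etale locally the boundary of a Gorenstein toric variety. So it is semi-log canonical, and $\omega_{X/S}$ is its dualizing sheaf \cite{Tsu}. By Gongyo's theorem \cite{Gon}, the canonical class of a projective semi-log canonical variety is torsion if it is numerically trivial. After a connected cyclic \'etale cover, we may thus assume that $\omega_{X/S}$ is trivial.

By Proposition~\ref{prop:smooth}, $X$ is the special fiber of a Kulikov model $\cX$. After a base change, the cover of Theorem~\ref{thm:class}(1) and its product decomposition are defined over $K$. By (b) and (a), the normalization of $\cX$ in this cover becomes a split Kulikov model $\cY$ after a further base change. The map $Y\to X$ is a finite Kummer \'etale surjection.

Propositions~\ref{prop:split} and~\ref{prop:hol} give (3), and Proposition~\ref{prop:leaf} gives (4). The latter also provides Kulikov models $\cF_i$ of the $W_i$, over a common base. Their product over $R$ is a Kulikov model of $\cY_K$, which proves (2). Finally, (1) follows from Propositions~\ref{prop:split} and~\ref{prop:hol} applied to each $\cF_i$.
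\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boch}]
Let $\tau$ be a non-zero log tensor on $X$. As $X$ is reduced and $Y\to X$ is surjective, the pull-back of $\tau$ to $Y$ is non-zero. It has no zeros by Proposition~\ref{prop:hol}, so $\tau$ has none.

Suppose that $X$ is the special fiber of a given Kulikov model $\cX$. A base change does not alter the space of log tensors which extend. So we may construct the finite cover $\pi\colon\cY\to\cX$ from this model, as in the previous proof. By Proposition~\ref{prop:hol}, $\pi^*\tau$ extends to a tensor $\widetilde\tau$ on $\cY$. Since $\cX$ is normal, there is a trace map $\pi_*\cO_\cY\to\cO_\cX$. If $\tau'$ is a local lift of $\tau$ to $\cX$, then $\widetilde\tau-\pi^*\tau'$ is divisible by $t$. Hence $\mathrm{Tr}(\widetilde\tau)/\deg\pi$ is an extension of $\tau$.
\end{proof}

\begin{example}\label{ex}
Let $l,q,f$ be general forms of degrees $1,3,4$ on $\PP^3$, and let $\mathcal K=\{lq=tf\}\subseteq\PP^3_R$. The special fiber is the union of a plane $V$ and a cubic surface $V'$, and $\mathcal K$ has $12$ nodes. Let $\mathcal E$ be a semistable model of an elliptic curve whose special fiber is a cycle of two rational curves $E,E'$. In $\mathcal K\times_R\mathcal E$, blow up $V\times E$ and then the strict transform of $V'\times E'$.

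At the worst points the local equations are $lq=xyf$ and $t=xy$, and the centers are $l=x=0$ and $q=y=0$. The result is covered by three smooth charts, in which $t$ equals
\[
xy,\qquad x\cdot q\cdot(y/q),\qquad l\cdot(x/l)\cdot y .
\]
Both blow-ups are small. We obtain a semistable Kulikov model of the product of a K3 surface and an elliptic curve.

Over $E\setminus E'$, the two-dimensional leaves are the union of $V'$ and the blow-up of $V$ in $12$ points. Over $E'\setminus E$, the $12$ points are blown up on $V'$ instead. The components of the smooth locus have Euler characteristics $15,9$ in the first case and $3,21$ in the second. Base changes and log modifications only add components of Euler characteristic zero to the smooth locus, so they cannot identify the two leaves. In a log modification of a product, on the other hand, all leaves through smooth points are log modifications of the same factor.
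\end{example}

\end{document}
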